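\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\tmix}{\tau_{\mathrm{mix}}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The mixing time of exponential random graphs at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhamidi, Bresler and Sly proved that the Glauber dynamics for a ferromagnetic exponential random graph on $n$ vertices mixes in $\Theta(n^2\log n)$ steps at high temperature and needs $e^{\Omega(n)}$ steps at low temperature. We determine the order of the mixing time, or of its logarithm when it is superpolynomial, for every choice of the parameters.

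At high temperature there is cutoff at an explicit time, with a window of order $n^2$. The low temperature phase splits in two: the mixing time is $e^{\Theta(n^2)}$ or $e^{\Theta(n)}$, according to an explicit criterion involving a single vertex. On the boundary of the high temperature phase the answer is polynomial or stretched exponential, and is decided by a correction of order $1/n$ to the drift of the edge density. In the edge--triangle model the orders $n^{5/2}$, $n^{8/3}$, $n^{8/3}\log n$ and $e^{\Theta(\sqrt n)}$ all occur there.
\end{abstract}

{\bf MSC2020 subject classification.} 60J10, 05C80, 82C20.

\section{Introduction}

An exponential random graph is a graph whose probability is proportional to the exponential of a linear combination of subgraph counts. The standard example rewards edges and triangles, and is meant to describe clustering in social networks. Such models are simulated and fitted by Markov chain Monte Carlo, so their usefulness depends on how quickly the chain equilibrates.

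Bhamidi, Bresler and Sly \cite{BBS} studied this question for the Glauber dynamics in the ferromagnetic case. They associated with the parameters a map $\varphi$ of the unit interval. If $\varphi$ has a single fixed point, of slope less than one, they showed that the mixing time is $\Theta(n^2\log n)$. If it has two fixed points of slope less than one, they showed that the mixing time is $e^{\Omega(n)}$. This leaves three questions. Is there cutoff in the first case? Is the exponent in the second case $n$, or $n^2$, the order of the number of spins? And what happens at the remaining, critical, parameters?

{\bf Our results:} We answer all three questions, for arbitrary subgraphs and all ferromagnetic parameters. There is cutoff throughout the high temperature phase. At low temperature each of the exponents $n$ and $n^2$ occurs on an open set of parameters, because a metastable phase can sometimes decay one vertex at a time. At critical parameters we find the order of the mixing time, and in the polynomial cases, with one exception, we prove cutoff and find its location. In the superpolynomial cases we do not determine the constant in the exponent.

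{\bf Relevant literature:} Chatterjee and Diaconis \cite{CD}, using the large deviation principle of Chatterjee and Varadhan \cite{CV}, identified the typical structure of the model. Ganguly and Nam \cite{GN} proved concentration inequalities at high temperature. Bresler, Nagaraj and Nichani \cite{BNN} proved rapid mixing from a suitable Erd\H os--R\'enyi start at low temperature, and Winstein \cite{Win} deduced concentration within a phase. The paper \cite{BNN} also found metastable states in which a single vertex has an atypical degree. That mechanism is the source of our low temperature criterion. We know of no earlier improvement to the orders of the worst-case bounds in \cite{BBS}.

Equilibrium fluctuations at the critical point were found recently by Liu, Shao, Shi and Xu \cite{LSSX} for triangles and by Miao and Zhao \cite{MZ} in general. They showed that a correction of order $1/n$ changes the scale of the fluctuations. The function $\Gamma$ below appears in \cite{MZ}, as does Lemma~\ref{l:sign} in the case of a global maximizer. We need this correction along trajectories far from equilibrium and at metastable points, and derive it by a different argument.

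For mean-field spin systems, cutoff and critical power laws go back to \cite{LLP} for the Ising model and \cite{Potts} for the Potts model; see \cite{SMZ} for the $p$-spin model. There the empirical distribution of the spins is a Markov chain, which is not true of the edge density here.

\subsection{Definitions and notation}

Let $\mathcal G_n$ be the set of graphs $x=(x_e)$ on $[n]$, ordered by inclusion, and let $N=\binom n2$. Fix finitely many graphs $G_1,G_2,\dots$ (at least two), where $G_i$ has $v_i$ vertices and $m_i$ edges. The graph $G_1$ is a single edge, and $m_i\ge2$ for $i\ge2$. Fix $\beta_1\in\mathbb R$ and $\beta_i>0$ for $i\geq 2$.

{\bf Gibbs measure:} Let $N_G(x)$ count the injective homomorphisms from $G$ to $x$. As in \cite{BBS},
\[
\mu(x)\propto e^{H(x)},\qquad H(x)=\sum_i\beta_i\,n^{2-v_i}N_{G_i}(x).
\]

{\bf Glauber dynamics and mixing time:} Write $\partial_eg(x)$ for the value of $g$ with $x_e$ set to $1$ minus its value with $x_e$ set to $0$, and put $\sigma(t)=1/(1+e^{-t})$. A step of the dynamics picks a uniform pair $e$ and makes it an edge with probability $f_e(x)=\sigma(\partial_eH(x))$. The functions $f_e$ are increasing and bounded away from $0$ and $1$. Let $\tmix(\eps)$ be the number of steps needed to come within total variation distance $\eps$ of $\mu$ from the worst start, and let $\tmix=\tmix(1/e)$.

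{\bf Phase identification:} Put $\chi(z)=z(1-z)$, $\ent(z)=-z\log z-(1-z)\log(1-z)$, and
\[
\Psi(z)=2\sum_i\beta_im_iz^{m_i-1},\qquad \varphi=\sigma\circ\Psi,\qquad \Phi(z)=\ent(z)+2\sum_i\beta_iz^{m_i}.
\]
The map $\varphi$ has finitely many fixed points, all in $(0,1)$, and $\varphi(z)-z$ has the sign of $\Phi'(z)$. A fixed point is \emph{attracting} if this sign changes from $+$ to $-$, \emph{repelling} if it changes from $-$ to $+$, and \emph{semistable} otherwise. At a fixed point $p$ write
\[
\varphi(z)-z=a(z-p)^k+O(|z-p|^{k+1}),\qquad a\ne0 .
\]
We call $k$ the \emph{order} of $p$, and call $p$ \emph{degenerate} if $k\ge2$.

Let $A_i$ be the number of pairs of adjacent edges of $G_i$, and $B_i$ the number of its triangles. Define
\begin{gather*}
A(z)=\sum_i\beta_iA_iz^{m_i-2},\qquad B(z)=\sum_i\beta_iB_iz^{m_i-3},\qquad \Gamma_0(z)=-\sum_i\beta_i\Big(\binom{v_i}2-1\Big)z^{m_i},\\
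\Gamma=\Gamma_0-\tfrac12\log(1-2A\chi)-A\chi+3B^2\chi^3 .
\end{gather*}
Since $A_i\le\binom{m_i}2$, we have
\begin{equation}\label{e:lambda}
\lambda(z):=2A(z)\sigma'(\Psi(z))\le\varphi'(z)/2 .
\end{equation}
At a non-repelling fixed point $p$ this gives $2A\chi=\lambda\le1/2$. So $\Gamma$ is defined near $p$, and we set $b=2\chi(p)\Gamma'(p)$.

Finally, the free energy of one vertex of degree $qn$ in a background of density $p$ is
\[
\Lambda_p(q)=\ent(q)+\sum_i\beta_i\sum_{j\in V(G_i)}p^{m_i-\deg j}q^{\deg j}.
\]
An attracting fixed point $p$ is \emph{robust} if $q=p$ is the unique maximizer of $\Lambda_p$ on $[0,1]$. Every global maximizer of $\Phi$ is robust, by \eqref{e:amgm} below.

\subsection{Results}

The following three theorems cover all parameters.

\begin{theorem}[High temperature]\label{t:high}
If $\varphi$ has a single fixed point $p^*$ and $\varphi'(p^*)<1$, then for every $\eps\in(0,1)$,
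\[
\tmix(\eps)=\frac{n^2\log n}{2(1-\varphi'(p^*))}+O_\eps(n^2).
\]
\end{theorem}

Suppose next that there is just one attracting fixed point $p^*$. All other fixed points are then semistable, so they have even order. Call such a point a \emph{trap} if $ab<0$. Lemma~\ref{l:sign} shows that $b<0$ whenever $k\ge3$. For a degenerate fixed point $p$ that is not a trap, define
\[
T_p=\begin{cases}
\dfrac{k-1}{2k^2}\,|a|^{-1/k}\,(n/|b|)^{1-1/k}\log n& k\text{ odd},\\[2mm]
\dfrac{2\pi}{k\sin(\pi/k)}\,|a|^{-1/k}\,(n/|b|)^{1-1/k}& k\text{ even and }ab>0,\\[2mm]
n^{2/3}& k=2\text{ and }b=0 .
\end{cases}
\]
Put $T_{p^*}=0$ if $p^*$ is not degenerate.

\begin{theorem}[Critical points]\label{t:crit}
Suppose that $p^*$ is the only attracting fixed point and that some fixed point is degenerate.
\begin{enumerate}
\item[(a)] If there is a trap, then $\tmix=\exp\Theta(n^{1-1/k})$, where $k$ is the largest order of a trap.
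\item[(b)] If there is no trap, then $\tmix=\Theta(n^2\max_pT_p)$.
\item[(c)] If there is no trap and $b\neq0$ at every degenerate fixed point, then for every $\eps\in(0,1)$,
\[
\tmix(\eps)\sim\frac{n^2}2\max\Big\{T_{p^*},\ \sum_{p>p^*}T_p,\ \sum_{p<p^*}T_p\Big\}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Low temperature]\label{t:low}
Suppose that $\varphi$ has at least two attracting fixed points.
\begin{enumerate}
\item[(a)] If at least two are robust, then $\tmix=e^{\Theta(n^2)}$. The lower bound holds for every chain with stationary law $\mu$ that changes $o(n^2)$ pairs per step.
\item[(b)] If only one is robust, then $\tmix=e^{\Theta(n)}$.
\end{enumerate}
\end{theorem}

Section~\ref{s:triangle} works out the edge--triangle model, in which every alternative above occurs.

\subsection{Idea of the proof}

\begin{itemize}
\item By \eqref{e:lambda}, the degrees feed back on themselves at most half as strongly as the edge density does. So even at a degenerate fixed point the density is the only slow variable. The burn-in lemma makes this quantitative.

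\item At high temperature we prove a pointwise gradient estimate with the sharp rate, by the method of Bakry and \'Emery \cite{BE}. See \cite{CCZ,Wang} for recent uses of that method for spin systems.

\item Near a degenerate fixed point, a slightly corrected density has drift close to $a(z-p)^k+b/n$ and noise of size $1/n$. All the exponents in Theorem~\ref{t:crit} come from this one-dimensional picture.

\item To turn this into total variation bounds, we alter the update probabilities so that all copies of the chain coalesce, and pay with a likelihood ratio. This is a discrete form of coupling by change of measure \cite{ATW}.

\item A robust fixed point is a strict local maximum of the free energy among all graphons, which gives a bottleneck of size $e^{-cn^2}$. Any other attracting point can be left by resampling the edges at one vertex after another. The Glauber dynamics can imitate this in time $e^{O(n)}$.
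\end{itemize}

\section{Proof of the main results}

Constants $c,C$ do not depend on $n$. We write $y\prec z$ if $|y|\le z\log^Cn$. An event has \emph{overwhelming probability} if it fails with probability at most $e^{-c\log^3n}$.

We work in continuous time, with each pair updated at rate one. The generator is $\cL g=\sum_e(f_e-x_e)\partial_eg$, and the semigroup is $P_t$. Let $\dd(t)$ be the worst distance to $\mu$ at time $t$, and $\bar\dd(t)$ the worst distance between two copies of the chain. Recall that $\dd\le\bar\dd\le2\dd$ and that $\bar\dd$ is submultiplicative \cite{LP}. Copies are always driven by the same clocks and uniform variables, which preserves their order. The next lemma converts our estimates into steps.

\begin{lemma}\label{l:time}
Let $\dd_0(m)$ be the worst distance to $\mu$ after $m$ steps. Then $\dd(t)\le\dd_0(m)+\mathbb P(\mathrm{Poisson}(Nt)<m)$. For every $\eps>0$ there is $K$ such that $\dd_0(m)\le\eps+K\dd((m-K\sqrt m)/N)$ for all large $m$, uniformly in $n$.
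\end{lemma}

\begin{proof}
The first bound holds because $\dd_0$ is nonincreasing. Write the discrete kernel as $cI+(1-c)P'$ with $P'$ stochastic. Then $m$ steps amount to a $\mathrm{Binomial}(m,1-c)$ number of steps of $P'$, and time $t$ to a $\mathrm{Poisson}((1-c)Nt)$ number. On the scale $\sqrt m$ both laws are asymptotically Gaussian in $\ell^1$. By Wiener's theorem the translates of a Gaussian span a dense subspace of $L^1(\mathbb R)$. So the binomial law is within $\eps$ of a signed combination of these Poisson laws with $Nt\ge m-K\sqrt m$, whose coefficients have absolute sum at most $K$. Integrate $P'^j(x,\cdot)-\mu$ against this approximation.
\end{proof}

\subsection{Subgraph counts}

Let $L_0=\max v_i$ and $L=10L_0$. All the small graphs used below have at most $L$ vertices. Write $\av\cdot$ for the average over ordered pairs of distinct vertices. For a symmetric $n\times n$ matrix $y$ with zero diagonal, and $U\subset[n]$ with $1\le|U|\le L$, put
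\[
\omega(y)=\frac{\|y\|_\op}n,\qquad d_U(y)=\frac1n\sum_w\prod_{u\in U}y_{uw},\qquad \alpha(y)=\omega(y)+\max_U|d_U(y)| .
\]
We also use the norms $\|y\|_2^2=n^{-2}\sum_{u,v}y_{uv}^2$ and $\|y\|_*^2=\max_un^{-1}\sum_vy_{uv}^2$, so that $\omega(y)\le\|y\|_2\le\|y\|_*$. For a graph $x$, let $\rho=\av x$ be its density and let $\bar x_{uv}=x_{uv}-\rho$ for $u\ne v$. The quantities $\omega$, $d_U$, $\alpha$ of a graph are those of $\bar x$. Put $\alpha_p=\alpha+|\rho-p|$.

For a graph $F$, let $\nu_F$ be the average of $\prod_{jj'\in E(F)}\bar x_{\phi(j)\phi(j')}$ over injections $\phi:V(F)\to[n]$. Isolated vertices have no effect and are not counted. A single edge has $\nu_F=0$. A \emph{rooted graph} $K$ has two nonadjacent roots, and its other vertices, called \emph{free}, are not isolated. Let $\nu_K(u,v)$ be the same average with the roots sent to $u,v$. If $\ell$ is an edge of $F$, then $F-\ell$ is rooted at the ends of $\ell$.

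\begin{lemma}\label{l:count}
Let $K$ be a rooted graph with at least one edge.
\begin{enumerate}
\item[(a)] $|\nu_K(u,v)|\le C(\alpha+1/n)$.
\item[(b)] $\|\nu_K\|_2\le C(\omega+1/n)$. The same bound holds for $\|\nu_K\|_*$ unless every edge of $K$ contains the first root.
\item[(c)] If $K$ has at least two edges and $\bar x=W+Q$ with bounded entries, then
\[
\|\nu_K\|_2\le C\big(\omega(W)+\alpha\|Q\|_2+1/n\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Dropping injectivity costs $O(1/n)$. For (a), average over one free vertex first.

For (b), pair $\nu_K$ with a test function $g(u,v)$ of norm one. Choose an edge $jj'$ of $K$ and fix the images of all other vertices. What multiplies $\bar x_{\phi(j)\phi(j')}$ is a function of $\phi(j)$ times a function of $\phi(j')$, because $jj'$ does not join the roots. The operator norm and Cauchy--Schwarz give the bound. For $\|\cdot\|_*$, keep $u$ fixed and choose an edge that avoids it.

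For (c), choose an edge that misses some free vertex, and write $W+Q$ on it. The term with $W$ is bounded as in (b). In the term with $Q$, average over the missed vertex first to gain a factor $\alpha$, and then use Cauchy--Schwarz. Such an edge exists unless $K$ is the path of length two between the roots. In that case $\nu_K=\bar x(W+Q)/n+O(1/n)$, and the bound follows from $\|\bar xy/n\|_2\le\omega(\bar x)\|y\|_2$ and its analogue with the factors exchanged.
\end{proof}

Substituting $x=\rho+\bar x$ in $\partial_{uv}H$ gives
\begin{equation}\label{e:field}
\partial_{uv}H=\Psi(\rho)+\frac2n\Gamma_0'(\rho)+\xi(u,v)+O(n^{-2}),\qquad \xi=\sum_Kc_K\nu_K .
\end{equation}
The sum is over nonempty rooted graphs with at most $L_0$ vertices, and the $c_K$ are bounded. The term $\Gamma_0'$ comes from the falling factorial $(n-2)_{v_i-2}$. Three rooted graphs have a single free vertex. Up to $O(1/n)$, their counts are $d_u$, $d_v$, $d_{\{u,v\}}$, and their coefficients are $2A(\rho)$, $2A(\rho)$, $6B(\rho)$. The only other $K$ with one edge has $\nu_K=O(1/n)$.

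\begin{lemma}\label{l:J}
Let $J_{e'e}=\partial_ef_{e'}\ge0$. This is $O(1/n)$ if $e$ and $e'$ share a vertex, and $O(n^{-2})$ otherwise. All row and column sums of $J$ equal $\varphi'(\rho)+O(\alpha+1/n)$. For $v\in e$ we have $\sum_{e'\ni v}J_{e'e}=\lambda(\rho)+O(\alpha+1/n)$. If $x^-\le x\le x^+$, then $\alpha_p(x)\le C(\alpha_p(x^-)+\alpha_p(x^+))$ for every $p$.
\end{lemma}

\begin{proof}
By \eqref{e:field}, $J_{e'e}=(\sigma'(\Psi(\rho))+O(\alpha+1/n))\partial_e\partial_{e'}H$. The sums of $\partial_e\partial_{e'}H$ over all $e'$, and over $e'\ni v$, are subgraph counts rooted at $e$. Expand them as in \eqref{e:field}. Their constant terms are $\Psi'(\rho)$ and $2A(\rho)$ up to $O(1/n)$, and Lemma~\ref{l:count}(a) bounds the rest. For the last claim, every degree of $x-x^-$ is at most $n(\alpha_p(x^-)+\alpha_p(x^+))$.
\end{proof}

We also need the effect of the dynamics on $\nu_F$. Flipping a pair changes one entry of $x$, and changes $\rho$ by $1/N$. Hence, if $g_F=\sum_{\ell\in E(F)}\nu_{F-\ell}$, symmetrized in $u,v$, then
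\begin{equation}\label{e:grad}
N\partial_{uv}\nu_F=g_F(u,v)-\av{g_F}+O(n^{-2}).
\end{equation}
Since $\av{\bar xg_F}=|E(F)|\nu_F$, it follows that
\begin{equation}\label{e:gen}
\cL\nu_F=-|E(F)|\,\nu_F+\sum_{\ell\in E(F)}\big\langle\nu_{F-\ell}\,(f-\av f)\big\rangle+O(n^{-2}).
\end{equation}

\subsection{Burn-in period}

A \emph{push} is a predictable scalar process with $|\eta_t|\le n^{-1/3}$. The pushed dynamics updates with probabilities $f_e+\eta_t$. A common push preserves the order of the copies. It does not change $f-\av f$, so \eqref{e:gen} remains valid. Everything in this subsection holds under any push.

We use two standard facts. First, by Freedman's inequality \cite{Fr}, a martingale with jumps at most $j$ and predictable quadratic variation at most $v$ deviates by $y$ with probability at most $2e^{-c\min(y^2/v,\,y/j)}$. Second, if $dy_t=-\kappa_ty_t\,dt+dM_t$ with $\kappa_t\asymp\kappa$, then integration by parts gives
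\begin{equation}\label{e:damp}
\big|y_t-y_0e^{-\int_0^t\kappa_s\,ds}\big|\le C\sup\{|M_s-M_{s'}|: s,s'\le t,\ |s-s'|\le1/\kappa\}.
\end{equation}
Here $M$ may include an error drift. When $\kappa\asymp1$, we may allow $\kappa_t$ to be merely bounded for a bounded total time.

Call a graph \emph{regular} if $\omega\le C_0n^{-1/2}$ and $|\nu_F|\le C_0/n$ for all nonempty $F$. The constant $C_0$ may increase at each use of the next lemma. The complete graph, the empty graph and a typical $G(n,q)$ are regular and have $\alpha\prec n^{-1/2}$. For a regular graph, \eqref{e:field} and Lemma~\ref{l:count}(b) give
\begin{equation}\label{e:crude}
\av f=\varphi(\rho)+O(1/n).
\end{equation}
Let $\cI=\{z:\lambda(z)\le0.55\}$. By \eqref{e:lambda}, it contains a neighbourhood of every non-repelling fixed point. Given a constant $T_0$, let $\zeta$ be the time at which the density has spent a total time $T_0$ outside $\cI$.

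\begin{lemma}\label{l:burn}
There are $\eps_1,C_1>0$, depending on $T_0$, with the following property. Let $X_0$ be regular with $\alpha(X_0)\le\eps_1$, let $n^{-1/2}\log^2n\le\delta\le\eps_1$, and let $T\ge1$. With probability at least $1-Tn^Ce^{-c\delta^2n}$, for all $t\le T\wedge\zeta$ the graph $X_t$ is regular and
\[
\alpha(X_t)\le C_1\big(e^{-t/5}\alpha(X_0)+\delta\big).
\]
\end{lemma}

\begin{proof}
Let $M_e$ be the martingale part of $X_e$. Put
\[
W_t=e^{-t}\bar X_0+\int_0^te^{s-t}\,dM_s,\qquad Q_t=\bar X_t-W_t=\int_0^te^{s-t}(f-\av f)(X_s)\,ds-\av{W_t}.
\]
The entries of $W_t$ lie in $[-1,1]$. We first show that, with the stated probability,
\begin{equation}\label{e:W}
\omega(W_t)\le Cn^{-1/2},\qquad \alpha(W_t)\le e^{-t}\alpha(X_0)+\delta\qquad(t\le T).
\end{equation}
Distinct $M_e$ never jump together, so $e^{|U|t}d_U(W_t)$ is a martingale. The martingale part of $d_U(W_t)$ has jumps and variance rate $O(1/n)$. Freedman's inequality and \eqref{e:damp} therefore control $d_U(W_t)$.

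For $\omega$, it suffices to bound $\sum g_ug_v(W_t-e^{-t}\bar X_0)_{uv}$ for $g$ in a net of $9^n$ unit vectors. Split the pairs as Kahn and Szemer\'edi do in \cite{FKS}. Pairs with $|g_ug_v|>n^{-1/2}$ contribute at most $2\sqrt n$. The others give a damped martingale with jumps $O(n^{-1/2})$ and bounded variance rate. It exceeds $K\sqrt n$ in a given unit time interval with probability at most $Ce^{-cKn}$. Taking $K$ large proves \eqref{e:W}.

Now suppose that $\rho\in\cI$ and $\alpha\le\eps_0$, for a small constant $\eps_0$. By \eqref{e:field}, $f_{uv}-\varphi(\rho)$ equals $\lambda(d_u+d_v)$, plus counts $\nu_K$ with at least two edges, plus $O(\xi^2+1/n)$. Since $\sum_ud_u=0$, we have $\|d_u+d_v\|_2\le\sqrt2\,\omega\le\sqrt2(\omega(W)+\|Q\|_2)$. As $0.55\sqrt2<4/5$, Lemma~\ref{l:count} gives
\[
\|f-\av f\|_2\le\tfrac45\|Q\|_2+C(\omega(W)+1/n).
\]
If every edge of $K$ contains the first root, then $\nu_K=d_u^{|E(K)|}+O(1/n)$. So Lemma~\ref{l:count} also gives $\|f-\av f\|_*\le\lambda\max|d_u|+C(\omega+\alpha^2+1/n)$. We have $|d_u|\le\alpha(W)+\|Q\|_*$ and $\alpha\le\alpha(W)+C\|Q\|_*$. Hence
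\[
\|f-\av f\|_*\le\tfrac45\|Q\|_*+C(\alpha(W)+\|Q\|_2+1/n).
\]
Outside $\cI$ both bounds hold with a constant in place of $4/5$.

Insert these bounds in the formula for $Q_t$. Gronwall's inequality gives first $\|Q_t\|_2\le Cn^{-1/2}$, and then $\|Q_t\|_*\le C(e^{-t/5}\alpha(X_0)+\delta)$, until $\zeta$ or until $\alpha$ exceeds $\eps_0$. For small $\eps_1$ the latter cannot happen first. This bounds $\omega$ and $\alpha$.

Finally, if $F$ has at least two edges, then \eqref{e:gen} and Lemma~\ref{l:count}(b) give $\cL\nu_F=-|E(F)|\nu_F+O(1/n)$. By \eqref{e:grad}, the martingale part has jumps $O(n^{-2})$ and variance rate $O(n^{-3})$. Its increments in unit time are $O(1/n)$ except with probability $e^{-cn}$. Apply \eqref{e:damp}.
\end{proof}

\begin{lemma}\label{l:macro}
Let $X_0$ be regular, with $\alpha(X_0)\prec n^{-1/2}$ and density bounded away from the repelling fixed points. Let $T_0$ be large. With overwhelming probability, the following hold up to time $n^3$.
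\begin{enumerate}
\item[(a)] The time $\zeta$ is not reached, $X_t$ is regular, and $\alpha(X_t)\prec n^{-1/2}$.
\item[(b)] Any given compact interval without fixed points is left by the density within bounded time, and is never crossed against the sign of $\varphi(z)-z$.
\end{enumerate}
If the bound on $\alpha$ is replaced by any small constant, the same holds up to time $e^{cn}$ with probability $1-e^{-cn}$.
\end{lemma}

\begin{proof}
Until $\zeta$, Lemma~\ref{l:burn} and \eqref{e:crude} show that $\rho$ has drift $\varphi(\rho)-\rho+o(1)$. Its martingale part has jumps and variance rate $O(n^{-2})$, so its increments in unit time are $o(1)$ except with probability $e^{-cn}$. This gives (b) until $\zeta$. Thus the density stays away from repelling points, and travels at most once between the neighbourhoods of any two other fixed points. So $\zeta$ is not reached if $T_0$ is large.
\end{proof}

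\subsection{Cutoff at high temperature}

\begin{proof}[Proof of Theorem~\ref{t:high}]
Put $\gamma=1-\varphi'(p^*)$, and let $X^+$ and $X^-$ start from the complete and empty graphs. The ratio $(z-\varphi(z))/(z-p^*)$ is bounded above and below by positive constants. By Lemma~\ref{l:macro} and \eqref{e:damp}, with overwhelming probability $\alpha_{p^*}(X_t^\pm)\le Ce^{-ct}+n^{-1/3}$ for all $t\le\log^2n$. On this event, Lemma~\ref{l:J} shows that at every graph between $X_t^-$ and $X_t^+$,
\begin{equation}\label{e:rows}
\text{all row and column sums of $J$ equal }1-\gamma+O(e^{-ct}+n^{-1/3}).
\end{equation}

Let $V_e=\partial_eP_tg$ and $|V|^2=|\nabla P_tg|^2=\sum_eV_e^2$. The discrete product rule gives
\[
(\partial_t-\cL)V_e=-V_e+\sum_{e'\ne e}J_{e'e}\big(V_{e'}+(1-2x_e)\partial_{e'}V_e\big).
\]
Also $\cL(V_e^2)\ge2V_e\cL V_e+c\sum_{e'}(\partial_{e'}V_e)^2$, because all flip rates are at least $c$. Since $\sum_{e'}J_{e'e}^2\le C/n$, this last sum of squares absorbs the terms containing $\partial_{e'}V_e$, and we obtain
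\[
(\partial_t-\cL)|V|^2\le-2\big(1-\|J\|_\op-C/n\big)|V|^2 .
\]
By the Feynman--Kac formula,
\begin{equation}\label{e:FK}
|\nabla P_tg|^2(x)\le\E_x\Big[e^{-2\int_0^t(1-\|J(X_s)\|_\op-C/n)\,ds}\,|\nabla g|^2(X_t)\Big].
\end{equation}
The norm of $J$ is at most its largest row or column sum, and is always bounded. So the failure of \eqref{e:rows} contributes at most $e^{C\log^2n-c\log^3n}\max|\nabla g|^2$, and
\begin{equation}\label{e:decay}
\max|\nabla P_tg|\le Ce^{-\gamma t}\max|\nabla g|\qquad(t\le\log^2n).
\end{equation}
We also have
\begin{equation}\label{e:var}
P_t(g^2)-(P_tg)^2\asymp\int_0^tP_s|\nabla P_{t-s}g|^2\,ds .
\end{equation}

Let $|g|\le1$. By \eqref{e:FK} and \eqref{e:var} with $t=1$, we have $|\nabla P_1g|\le C$. So $|\nabla P_tg|\le Ce^{-\gamma t}$ for $1\le t\le\log^2n$. Differentiate the mean of $P_tg$ under the product measure with marginals $sx+(1-s)y$ with respect to $s$. This gives $|P_tg(x)-P_tg(y)|\le\sqrt N\max|\nabla P_tg|$. Hence $\dd(t)\le Cne^{-\gamma t}$ in this range.

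For the lower bound, \eqref{e:decay} and \eqref{e:var} show that the number of edges has variance $O(N)$ at times up to $\log^2n$. By the upper bound, the same is true under $\mu$. Let $D$ be the number of pairs on which $X^+$ and $X^-$ differ. Its drift is $-D+\sum_e(f_e(X^+)-f_e(X^-))$. So \eqref{e:rows} gives $\E D_t\ge cNe^{-\gamma t}$ for $t\le\gamma^{-1}\log n$. The mean edge count of one of the two chains therefore differs from that of $\mu$ by at least half as much. Chebyshev's inequality gives $\dd(t)\ge1-Ce^{2\gamma t}/n^2$. Lemma~\ref{l:time} finishes the proof.
\end{proof}

\subsection{The edge density near a degenerate fixed point}

Let $\bG$ be the set of regular graphs with $\alpha\prec n^{-1/2}$, and with $\nu_F\prec n^{-2}$ for every $L_0$-colourable $F$ with at least four vertices.

For nonempty rooted graphs $K_1,\dots,K_m$, let $K_1\cdots K_m$ be the graph obtained by gluing them at the roots. At a regular graph,
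\begin{equation}\label{e:glue}
\av{\nu_{K_1}\cdots\nu_{K_m}}=\nu_{K_1\cdots K_m}+O(n^{-2}),
\end{equation}
with one exception. If $m=2$ and $K_1=K_2$ has a single free vertex, then $\chi(\rho)^{|E(K_1)|}/n$ must be added. To see this, sort the maps by coincidences among free vertices of different factors. Each coincidence costs a factor $1/n$. A single coincidence can double only edges to the roots, and these reduce by $\bar x_e^2=\chi+(1-2\rho)\bar x_e$. Outside the exceptional case some edge is not doubled, so regularity supplies a second factor $1/n$. The same argument, applied to $\nu_{F'}\,\nu_{\rm edge}=0$, shows that $\nu_F=O(n^{-2})$ whenever $F$ has an isolated edge.

\begin{lemma}\label{l:fine}
Under the hypotheses of Lemma~\ref{l:burn}, with overwhelming probability $X_t\in\bG$ for all $t$ with $\log^2n\le t\le n^3\wedge\zeta$.
\end{lemma}

\begin{proof}
After time $C\log n$ we have $\alpha\prec n^{-1/2}$, by Lemma~\ref{l:burn}. We bound $\nu_F$ by downward induction on the number $v$ of vertices of $F$. Each step uses a further time $C\log n$.

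If $v>3L_0$, then $F$ has an independent set of size four. Averaging over these four vertices first gives $|\nu_F|\le C(\alpha^4+\alpha^2/n+n^{-2})\prec n^{-2}$.

Now let $4\le v\le3L_0$. We may assume that $F$ has no isolated edge. In \eqref{e:gen}, expand $f$ to second order in $\xi$. The remainder contributes $\prec n^{-2}$ by Lemma~\ref{l:count}(a). The constant term contributes $O(n^{-2})$ by \eqref{e:crude} and regularity. Each $F-\ell$ has at least two free vertices. So by \eqref{e:glue} the other terms are, up to $O(n^{-2})$, bounded multiples of $\nu_{F'}$, where $F'=(F-\ell)K_1$ or $F'=(F-\ell)K_1K_2$.

These graphs are $L_0$-colourable, since the ends of $\ell$ have different colours in $F$. Removing $\ell$ isolates at most one vertex, and each $K_i$ adds at least one. So $F'$ has more than $v$ vertices, except when $\ell$ is a pendant edge and the only factor $K_1$ is a single edge at its inner end. In that case $F'=F$, with coefficient $\lambda+O(1/n)$. By induction,
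\[
\cL\nu_F=-\big(|E(F)|-\lambda\cdot\#\{\text{pendant edges of }F\}\big)\nu_F+O(n^{-2}\log^Cn),
\]
and the rate in brackets is at least $0.45$ on $\cI$.

The graph $(F-\ell)(F-\ell)$ is $L_0$-colourable and has at least $2v-3>v$ vertices. So $\av{\nu_{F-\ell}^2}\prec n^{-2}$. By \eqref{e:grad}, the martingale part of $\nu_F$ has variance rate $\prec n^{-4}$ and jumps $O(n^{-2})$. Freedman's inequality and \eqref{e:damp} give $\nu_F\prec n^{-2}$.
\end{proof}

Fix a degenerate non-repelling fixed point $p$, of order $k$. Let $\wedge$ be the path with two edges and $\triangle$ the triangle. For graphs with density near $p$, define
\[
Z=\rho+\frac{\chi A'+2\chi\chi'A^2}{1-2A\chi}\,\nu_\wedge+\frac23\chi B'\,\nu_\triangle ,
\]
with the coefficients evaluated at $\rho$. Put $F_n(z)=\varphi(z)-z+2\chi(z)\Gamma'(z)/n$.

\begin{lemma}\label{l:drift}
We have $N\partial_eZ=1+O(\alpha+1/n)$. At regular graphs, $Z=\rho+O(1/n)$ and $\cL Z=\varphi(\rho)-\rho+O(1/n)$. On $\bG$,
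\begin{align}
\cL Z&=F_n(\rho)+O\big(n^{-2}\log^Cn+|\rho-p|^k/n\big)\label{e:drift1}\\
&=F_n(Z)+O\big(n^{-2}\log^Cn+|Z-p|^{k-1}/n\big).\label{e:drift2}
\end{align}
\end{lemma}

\begin{proof}
The first claims follow from \eqref{e:grad}, \eqref{e:gen} and \eqref{e:crude}. Now work on $\bG$, and write $\simeq$ for equality up to the error in \eqref{e:drift1}. Only counts with at most three vertices matter. Averaging the expansion \eqref{e:field} and using \eqref{e:glue}, we get
\begin{gather*}
\av\xi\simeq2A'\nu_\wedge+2B'\nu_\triangle,\qquad
\av{\xi^2}\simeq8A^2\Big(\nu_\wedge+\frac\chi n\Big)+\frac{36B^2\chi^2}n,\qquad \av{\xi^3}\simeq\av{\xi^4}\simeq0,\\
\av{\nu_{\wedge-\ell}\,\xi}\simeq2A\Big(\nu_\wedge+\frac\chi n\Big),\qquad
\av{\nu_{\triangle-\ell}\,\xi}\simeq\frac{6B\chi^2}n,\qquad
\av{\nu_{\wedge-\ell}\,\xi^2}\simeq\av{\nu_{\triangle-\ell}\,\xi^2}\simeq0 .
\end{gather*}
The first two derivatives of $\sigma$ at $\Psi(\rho)$ are $\chi$ and $\chi\chi'$, up to $O(|\rho-p|^k)$. So Taylor's formula and \eqref{e:gen} give
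\begin{align*}
\cL\rho&\simeq\varphi(\rho)-\rho+2\chi\Big(\frac{\Gamma_0'}n+A'\nu_\wedge+B'\nu_\triangle\Big)+\chi\chi'\Big(4A^2\Big(\nu_\wedge+\frac\chi n\Big)+\frac{18B^2\chi^2}n\Big),\\
\cL\nu_\wedge&\simeq-2(1-2A\chi)\nu_\wedge+\frac{4A\chi^2}n,\qquad\qquad
\cL\nu_\triangle\simeq-3\nu_\triangle+\frac{18B\chi^3}n .
\end{align*}
Moreover $\cL(g(\rho)\nu_F)\simeq g(\rho)\cL\nu_F$ for smooth $g$. In $\cL Z$ the terms in $\nu_\wedge$ and $\nu_\triangle$ cancel. What remains is
\[
\varphi(\rho)-\rho+\frac{2\chi}n\Big(\Gamma_0'+\frac{2A\chi}{1-2A\chi}(A\chi)'+3(B^2\chi^3)'\Big)=F_n(\rho).
\]
This proves \eqref{e:drift1}, and \eqref{e:drift2} follows from $Z-\rho=O(1/n)$.
\end{proof}

A push adds $(1+o(1))\eta$ to the drift of $Z$. The martingale part of $Z$ has jumps and variance rate $O(n^{-2})$. In particular, for smooth $G$,
\begin{equation}\label{e:ito}
\cL G(Z)=G'(Z)\cL Z+O(n^{-2}\sup|G''|).
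\end{equation}

\begin{lemma}\label{l:sign}
If $k\ge3$, then $b<0$.
\end{lemma}

\begin{proof}
At $p$ we have $\Phi''=\Phi'''=0$, that is, $\Psi'=1/\chi$ and $\Psi''=(2p-1)/\chi^2$. Since $\Psi''\ge0$, we get $\chi'(p)\le0$. Use $\binom{v_i}2\ge m_i$ and $3B_i\le A_i\le\binom{m_i}2$, term by term. This gives $\Gamma_0'\le-p\Psi'/2$, $A\le\Psi'/4$, $A'\le\Psi''/4$, $B\le A/(3p)$ and $B'\le A'/(3p)$. Also $0\le2A\chi/(1-2A\chi)\le1$. Hence
\[
\Gamma'(p)\le-\frac1{2(1-p)}+\frac{2p-1}{4p(1-p)}+\frac{2p-1}{24p^2}\le-\frac1{4(1-p)}+\frac1{24}<0.\qedhere
\]
\end{proof}

\subsection{Coupling by change of measure}

Suppose that processes $X^x$, one for each initial graph $x$, are driven by common clocks and uniform variables. Suppose that $X^x$ updates with predictable probabilities $g^x_e\in(0,1)$. The \emph{cost} of this coupling up to time $T$ is
\[
\max_x\int_0^T\sum_e\big(g_e^x-f_e(X^x)\big)^2\,dt .
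\]
For example, a push costs $N\int\eta_t^2\,dt$.

\begin{lemma}\label{l:cost}
Suppose that the cost is surely at most $\mathcal C$, and that all the $X^x_T$ coincide with probability at least $1-\eps$. Then $\bar\dd(T)\le2\eps+(e^{C\mathcal C}-1)^{1/2}$. If $\eps\le1/2$, then also $\bar\dd(T)\le1-e^{-C\mathcal C}/32$.

Under the bound on the cost alone, a set of paths of probability $q$ for the Glauber dynamics from $x$ has probability at most $(qe^{C\mathcal C})^{1/2}$ for $X^x$.
\end{lemma}

\begin{proof}
Let $\mathbb Q$ be the law of the coupling. Define $\mathbb P^x$ by reweighting each uniform variable so that it falls below $g_e^x$ with probability $f_e(X^x)$. Under $\mathbb P^x$, the process $X^x$ is the Glauber dynamics. Each update multiplies $R^x=d\mathbb Q/d\mathbb P^x$ by a factor whose conditional $\mathbb Q$-mean is $1+(g-f)^2/(f(1-f))$. Hence $\E_{\mathbb P^x}(R^x)^2=\E_{\mathbb Q}R^x\le e^{C\mathcal C}$. Cauchy--Schwarz gives the first and last claims.

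Now fix $x$ and $x'$. With $\mathbb Q$-probability at least $1/4$, coalescence occurs and $R^x,R^{x'}\le8e^{C\mathcal C}$. So the laws at time $T$ of the Glauber chains from $x$ and $x'$ share mass at least $e^{-C\mathcal C}/32$.
\end{proof}

In applications we trap all the $X^x$ between two \emph{envelopes} $X^-\le X^+$. We stop all modifications as soon as one of our estimates fails or the budget is exceeded. Expectations are restricted to the event that this has not yet happened.

\begin{lemma}\label{l:end}
Let $p$ be an attracting fixed point. Suppose that the envelopes are regular, with $\alpha\prec n^{-1/2}$ and densities in a small fixed neighbourhood of $p$. Then all copies can be made to coalesce with probability $1-o(1)$ at cost $o(1)$. The time needed is at most $\log^2n$ if $k=1$, and at most $(1+\eps')T_p$ for any fixed $\eps'>0$ if $k\ge3$.
\end{lemma}

\begin{proof}
If $k=1$, then by Lemmas~\ref{l:J} and~\ref{l:macro} the number $D$ of disagreements between the envelopes has drift at most $-cD$. No modification is needed.

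Let $k\ge3$, so that $a,b<0$, and put $h=n^{-1/k}$. Near $p$ the function $F_n$ has a unique zero $z_*$, and $z_*-p\sim-(b/an)^{1/k}$. Put
\[
\kappa=-F_n'(z_*)\sim k|a|^{1/k}(|b|/n)^{1-1/k},\qquad w=n^{-1}\kappa^{-1/2}\asymp n^{-1/2-1/(2k)} .
\]
Then $T_p\sim\kappa^{-1}\log(h/w)$. Fix small constants $\delta,\eps>0$.

\emph{Approach.} Wait for time $\log^2n$, so that both envelopes stay in $\bG$ from then on. Where $|z-z_*|\ge\delta h$, we have $|F_n(z)|\ge c_\delta(|z-p|^k+1/n)$. Apply \eqref{e:drift2} and \eqref{e:ito} with $|G'|=1/|F_n|$, for which $|G''|\le C_\delta h^{-k-1}=o(n^2)$. This shows that each envelope reaches $|Z-z_*|\le\delta h$ in expected time $O_\delta(1/\kappa)=o(T_p)$.

For $|z-z_*|\le2\delta h$ we have $F_n'(z)=-(1+O(\delta))\kappa$. In time $1/\kappa$, the martingale part of $Z$ and the error in \eqref{e:drift2} contribute at most $w\log^2n$, with overwhelming probability. So by \eqref{e:damp}, if time is counted from the arrival,
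\begin{equation}\label{e:linear}
Z_t-z_*=(Z_0-z_*)\,e^{-(1+O(\delta))\kappa t}+O(w\log^2n).
\end{equation}
Once both envelopes have arrived, let $S=N(Z(X^+)-Z(X^-))$. By Lemmas~\ref{l:J} and~\ref{l:drift}, $S=(1+o(1))D$. By \eqref{e:drift1}, the drift of $S$ is at most $-(1-C\delta)\kappa S+\log^Cn$. Hence, after a further time $(1+C\delta+C\eps)T_p$,
\[
\E D\le n^{2-3\eps}w,\qquad\text{and from then on}\quad |Z(X^\pm)-z_*|\prec w .
\]

\emph{Steering.} Now let each copy $X$ update with probabilities $(1-\theta)f_e(X)+\theta f_e(X^-)$, for a parameter $\theta\in(0,1)$. Let $\hat X$ be the copy that starts from $X^+$ and follows this rule. All the copies stay between $X^-$ and $\hat X$, and $\hat X\le X^+$. We cap the cost of steering at a level that tends to zero slowly. By the last claim of Lemma~\ref{l:cost}, $\hat X$ then stays in $\bG$ with overwhelming probability.

From now on $D$ and $S$ refer to $\hat X$ and $X^-$. Let $D_v$ be the number of disagreements at the vertex $v$, and put
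\[
\Delta_e=f_e(\hat X)-f_e(X^-),\qquad \Sigma=\frac1n\sum_vD_v^2\le2D .
\]
By Lemma~\ref{l:J}, $\Delta_{uv}\le C(D_u+D_v)/n+CD/n^2$. So cost accrues at rate at most $\theta^2\sum_e\Delta_e^2\le C\theta^2\Sigma$. The same lemma gives $\sum_{e\ni v}\Delta_e\le\frac35D_v+CD/n$, and each disagreement is refreshed at rate one. The drift of $\Sigma$ is therefore at most
\[
-\tfrac45\Sigma+CD^2/n^2+CD/n\le-\tfrac45\Sigma+wD\log^Cn ,
\]
since $D\prec n^2w$. So a period of constant $\theta$ has expected cost
\begin{equation}\label{e:cost}
\prec\theta^2\,\E D_{\rm start}+\theta^2w\,\E\int D_t\,dt .
\end{equation}

First use $\theta_1=n^\eps\kappa$ for time $\theta_1^{-1}\log^2n$. We have $\sum_e\Delta_e=(1+o(1))D$, and $F_n'<0$ near $z_*$. So the drift of $S$ is at most $-\theta_1S/2+\log^Cn$. At the end of this period $\E D\prec1/\theta_1\le1/\kappa$. By \eqref{e:cost} and $\kappa\le Cn^{-2/3}$, the expected cost is
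\[
\prec(\theta_1^2+\theta_1w)n^{2-3\eps}w+w\le Cn^{-\eps}.
\]

Then use $\theta_2=n^{-1/2+\eps}$ for time $\theta_2^{-1}\log^2n$. Near $p$ we have $\varphi'\le1$, so Lemma~\ref{l:J} gives $\sum_e\Delta_e\le(1+n^{-1/2}\log^Cn)D$. The drift of $D$, which is $-D+(1-\theta_2)\sum_e\Delta_e$, is at most $-\theta_2D/2$. So $D=0$ at the end with probability $1-o(1)$. The expected cost is $\prec\theta_2^2/\kappa\asymp n^{2\eps-1/k}$.

Both periods have length $o(T_p)$, and by Markov's inequality the cap is reached with probability $o(1)$.
\end{proof}

\subsection{Mixing at the critical points}

Assume the hypotheses of Theorem~\ref{t:crit}. The envelopes $X^+$ and $X^-$ start from the complete and empty graphs, so Lemmas~\ref{l:macro} and~\ref{l:fine} apply to them. The upper envelope must cross the fixed points above $p^*$, which have $a<0$. The lower envelope must cross those below $p^*$, which have $a>0$. We treat the first case; the second follows by reversing all signs.

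\begin{lemma}\label{l:pass}
Let $p>p^*$ be a fixed point, and consider the time that $X^+$ needs to cross a small fixed neighbourhood of $p$.
\begin{enumerate}
\item[(a)] If $b<0$, then without a push this time is $(1+o(1))T_p$ with probability $1-o(1)$.
\item[(b)] If $b=0$, then without a push it is at least $cn^{2/3}$ with probability $0.9$. With a constant push of size $O(n^{-4/3})$ its expectation is $O(n^{2/3})$.
\item[(c)] If $b>0$, then without a push it is at least $\exp(cn^{1-1/k})$ with probability $1-o(1)$. With a constant push of size $O(1/n)$ its expectation is $O(n^{1-1/k})$.
\end{enumerate}
The upper bounds also hold from any time between $\log^2n$ and $n^2$ at which $X^+$ is in the neighbourhood. In (a) and (b) we assume that the crossing begins before time $n^2$.
\end{lemma}

\begin{proof}
Put $y=Z-p$ and $h=n^{-1/k}$. At regular graphs the drift of $y$ is at least $-C(y^2+1/n)$. So without a push, $y$ stays above $\log^{-3}n$ until time $\log^2n$, after which \eqref{e:drift2} applies.

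(a) Here $-F_n\asymp y^k+1/n$, and the error in \eqref{e:drift2} is $o(|F_n|)$. Take $G'=1/|F_n|$ in \eqref{e:ito}. Then $G(Z)$ has drift $-1+o(1)$ and bounded variance rate. The increment of $G$ across the neighbourhood, or across its part below $p+\log^{-3}n$, is
\[
(1+o(1))\int_{\mathbb R}\frac{dy}{|a|y^k+|b|/n}=(1+o(1))T_p .
\]

\emph{Upper bounds in (b) and (c).} Put $r=n^{-2/3}$ in case (b), where $k=2$, and $r=h$ in case (c). In both cases $\cL Z\le-cy^k+Cr^k$ on $\bG$, and $n^2r^{k+1}\ge1$. Fix a large constant $M$. A push $\eta=-Rr^k$ with $R$ large makes the drift at most $-c(y^k+(Mr)^k)$. Take $G'=1/(y^k+(Mr)^k)$. The last term of \eqref{e:ito} is $O(M^{-k-1})$, so $G(Z)$ has drift at most $-c/2$. The range of $G$ is $O(r^{1-k})$, which gives the claims.

\emph{Lower bound in (b).} For $|y|\le r$ the drift is $O(r^2)$. In time $c/r$ the drift moves $y$ by $O(cr)$, and the martingale part has standard deviation $O(\sqrt c\,r)$. For small $c$ this interval is therefore unlikely to be crossed.

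\emph{Lower bound in (c).} Put $T=nh=n^{1-1/k}$. By the last part of Lemma~\ref{l:macro}, we may assume that up to time $e^{cn}$ the chain is regular, has $\alpha\le\eps_1$, and does not reach $\zeta$. On an interval $|y|\le c_0h$, the drift of $Z$ is at least $c/n$ on $\bG$, and at least $-C/n$ otherwise.

Suppose that this interval is crossed downwards. Consider the crossing itself if it lasts less than $KT$, and a piece of it of length $KT$ otherwise, where $K$ is a large constant. In either case there is a period of length at most $KT$ in which one of two things happens. Either the martingale part falls by $ch$, or the chain spends time $cT$ outside $\bG$.

By Freedman's inequality, the first event has probability at most $e^{-cT}$ for a period starting in a given unit interval. For the second, divide time into blocks of length $\log^2n$. Apply Lemma~\ref{l:fine} at the start of one block. Conditionally on the past, the chain leaves $\bG$ during the next block with probability at most $e^{-c\log^3n}$. The second event requires this for $cT/\log^2n$ blocks of the same parity, chosen from at most $n$ blocks. So it has probability at most $e^{-cT\log n}$. A union bound over $e^{c'T}$ starting times completes the proof.
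\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
\emph{Upper bounds.} Wait for time $\log^2n$. Take $X^+$ across the fixed points above $p^*$, one at a time, using the pushes of Lemma~\ref{l:pass}. Then do the same for $X^-$. Each push is applied to all copies, and by Lemma~\ref{l:macro} no crossing is undone. Allow each crossing a large constant times its expected duration. A point with $b=0$ then costs $O(1)$, and a trap costs $O(n^{1-1/k})$. Finish with Lemma~\ref{l:end}. All copies coalesce with probability at least $1/2$, so Lemma~\ref{l:cost} and submultiplicativity give the upper bounds in (a) and (b).

In case (c) there are no pushes, so the two envelopes make their crossings simultaneously. The total cost is $o(1)$, and the time is at most
\[
(1+2\eps')\Big(T_{p^*}+\max\Big\{\sum_{p>p^*}T_p,\sum_{p<p^*}T_p\Big\}\Big).
\]
The two terms have different orders, so their sum is asymptotic to the larger one. The first bound of Lemma~\ref{l:cost} applies.

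\emph{Lower bounds.} The point $p^*$ is the unique maximizer of $\Phi$, so under $\mu$ the density tends to $p^*$ in probability \cite[Theorem 4.2]{CD}. The chain is thus far from $\mu$ until both envelopes have made all their crossings. Lemma~\ref{l:pass} gives all the lower bounds except the one by $T_{p^*}$.

Let $p^*$ be degenerate, and use the notation of the proof of Lemma~\ref{l:end}. Start two copies from typical samples of $G(n,z_*\pm\delta h/2)$. In the first $\log^2n$ units of time, $Z$ moves by $o(h)$. By \eqref{e:linear}, up to time $(1-C\delta)T_{p^*}$ the two copies stay on opposite sides of the window $|\rho-z_*|\le w\log^3n$. This gives the bound in (b). In case (c), both envelopes eventually lie in that window with probability $1-o(1)$, without any modification. So $\mu$ is concentrated there, and $\dd((1-C\delta)T_{p^*})\to1$. Lemma~\ref{l:time} converts all these bounds into steps.
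\end{proof}

\subsection{Slow mixing in the low temperature regime}

Every $G_i$ with $i\ge2$ has a vertex with $0<\deg j<m_i$. The weighted arithmetic--geometric mean inequality and direct differentiation therefore give, for $0<p<1$,
\begin{equation}\label{e:amgm}
\Lambda_p(q)-\Lambda_p(p)<\Phi(q)-\Phi(p)\quad(q\ne p),\qquad \Lambda_p'(p)=\Phi'(p),\qquad \partial_p\partial_q\Lambda_p(q)>0\quad(0<q<1).
\end{equation}

For a graphon $W$ put $\mathcal F(W)=\iint\ent(W)+2\sum_i\beta_it(G_i,W)$, where $t$ is the homomorphism density.

\begin{lemma}\label{l:local}
Let $p$ be robust. If $\|W-p\|_\square$ is small and $\rho=\iint W$, then $\mathcal F(W)\le\Phi(\rho)-c\|W-\rho\|_2^2$.
\end{lemma}

\begin{proof}
Put $U=W-\rho$ and $d(x)=\int U(x,y)\,dy$. The norm $\|U\|_\op$ tends to zero with the cut norm, and $\|d\|_2\le\|U\|_\op\le\|U\|_2$. Expand $t(G_i,\rho+U)$ over subsets $F$ of the edges. Terms with an isolated edge vanish. Any other nonempty $F$ that is not a star contains a triangle, or two disjoint edges and a third edge. Use the operator norm on the third edge, as in Lemma~\ref{l:count}, and the $L^2$ norm on the other two. This gives $|t(F,U)|\le\|U\|_\op\|U\|_2^2$.

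Let $I_\rho(q)$ be the relative entropy of Bernoulli$(q)$ with respect to Bernoulli$(\rho)$. Let $S_\rho$ be the polynomial $\Lambda_\rho-\ent$ minus its tangent line at $\rho$. Summing over the stars gives
\[
\mathcal F(W)=\Phi(\rho)+2\int S_\rho(\rho+d)-\iint I_\rho(W)+O(\|U\|_\op\|U\|_2^2).
\]
Robustness says that $S_p(q)<I_p(q)$ for $q\ne p$. As $q\to p$, their ratio tends to $2A\chi\le1/2$. By continuity, $S_\rho\le(1-c)I_\rho$ for $\rho$ near $p$. Since $I_\rho(W)\ge2U^2$, it remains to prove that for each $\eps>0$,
\begin{equation}\label{e:ent}
\iint I_\rho(W)\ge2(1-\eps)\int I_\rho(\rho+d)-C_\eps\|d\|_2^3 .
\end{equation}

Let $\psi(s)=\log(1-\rho+\rho e^s)-\rho s$, so that $I_\rho(q)\ge s(q-\rho)-\psi(s)$ for all $s$. Let $g(x)$ be $I_\rho'(\rho+d(x))$, truncated to $[-M,M]$. For large $M$ we have $gd-\psi(g)\ge(1-\eps)I_\rho(\rho+d)$. Taking $s=g(x)+g(y)$ gives
\[
\iint I_\rho(W)\ge2\int gd-\iint\psi(g(x)+g(y)).
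\]
Now $\psi(s+s')=\psi(s)+\psi(s')+\chi ss'+O(|ss'|(|s|+|s'|))$ and $g=d/\chi+O(d^2)$. Since $\int d=0$, the last integral is $2\int\psi(g)+O(\|d\|_2^3)$. This proves \eqref{e:ent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:low}(a)]
We use the large deviation principle of \cite{CV}, with the continuous tilt $H$ as in \cite{CD}. It says that $N^{-1}\log\sum_{x\in\mathcal A}e^{H(x)}$ is at most $\sup_{\mathcal A}\mathcal F+o(1)$ if $\mathcal A$ is closed in the cut metric, and at least $\sup_{\mathcal A}\mathcal F-o(1)$ if $\mathcal A$ is open.

A robust point $p$ is a strict local maximum of $\Phi$. So for small $\eps$, Lemma~\ref{l:local} gives $\mathcal F\le\Phi(p)-c$ on the shell $\eps\le\|W-p\|_\square\le2\eps$. The measure of the shell is therefore at most $e^{-cn^2}$ times that of the ball it surrounds. A chain that changes $o(n^2)$ pairs per step cannot jump over the shell. One of two such disjoint balls has measure at most $1/2$, and the bottleneck bound \cite[Chapter 7]{LP} gives $\tmix\ge e^{cn^2}$. For the upper bound, from every graph the Glauber dynamics is at the empty graph at time one with probability at least $e^{-Cn^2}$.
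\end{proof}

From now on $p^*$ is the only robust point, and hence the unique maximizer of $\Phi$. Put $\Psi_r(q)=(\Lambda_r-\ent)'(q)$. Every maximizer $q$ of $\Lambda_r$ satisfies $\sigma(\Psi_r(q))=q$.

\begin{lemma}\label{l:down}
Let $p>p^*$ be attracting, and let $q_0$ be the least maximizer of $\Lambda_p$. Then $p^*\le q_0<p$ and $\varphi(q_0)<q_0$.
\end{lemma}

\begin{proof}
Suppose that $q_0\ge p$, and let $\hat p$ maximize $\Phi$ on $[p,1]$. Then $\hat p$ is attracting. By \eqref{e:amgm}, it is the unique maximizer of $\Lambda_{\hat p}$ on $[p,1]$. For $q<p$, the last part of \eqref{e:amgm} gives $\Lambda_{\hat p}(q)-\Lambda_{\hat p}(q_0)\le\Lambda_p(q)-\Lambda_p(q_0)<0$. So $\hat p$ is robust, a contradiction. The same monotonicity, applied to $p^*$ and $p$, gives $q_0\ge p^*$. Finally, $\varphi(q_0)=\sigma(\Psi_{q_0}(q_0))<\sigma(\Psi_p(q_0))=q_0$.
\end{proof}

A \emph{star update} at $v$ resamples all pairs containing $v$ from their conditional law under $\mu$. By Holley's inequality this law is increasing in the rest of the graph, also after some of these pairs have been fixed. Sampling the pairs one at a time with common uniform variables thus preserves the order of all copies. A \emph{sweep} performs star updates at $v=1,\dots,n$ in turn.

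\begin{lemma}\label{l:sweep}
Fix $0<q<q'<\bar r<1$ with $\sigma(\Psi_{\bar r}(q))<q'$. Let $Y$ be a random graph whose law is invariant under relabelling. Suppose that $\omega(Y)\le C_0n^{-1/2}$, that $\alpha(Y)=o(1)$, and that its density $r=\bar r+o(1)$ satisfies
\begin{equation}\label{e:margin}
\max_{[q,1]}\Lambda_r\le\max_{[0,1]}\Lambda_r-Kn^{-1/2}.
\end{equation}
If $K$ is large in terms of $C_0$, then the result of a sweep from $Y$ can be coupled to lie below $G(n,q')$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Condition on the isomorphism class of $Y$. We show by induction on $v$ that, outside an event of probability $o(1/n)$, the new star at $v$ lies below a Bernoulli$(q')$ vector that is independent of the past. This implies the lemma.

Since $q'<r$, the induction hypothesis puts the graph before step $v$ below the following graph $z$. It has independent Bernoulli$(r)$ entries on the pairs that meet $\{1,\dots,v-1\}$, and it agrees with $Y$ elsewhere. With overwhelming probability $\|z-r\|_\op\le C\sqrt n$ and all degrees of $z$ are $(r+o(1))n$. For the degrees we use that the labelling of $Y$ is uniform. By monotonicity it suffices to consider the law $\mu_v$ of the neighbourhood $S$ of $v$, given the background $z$.

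Replace the edges of $z$ by the constant $r$ one at a time, as in Lemma~\ref{l:count}(b). Uniformly in $S$, this gives
\[
\mu_v(S)\propto\exp\big\{n(\Lambda_r-\ent)(|S|/n)+O(\sqrt n)\big\}.
\]
So by \eqref{e:margin}, $\mu_v(|S|>qn)\le e^{-\sqrt n}$. Given $|S|$, the law $\mu_v$ has density at most $e^{C\sqrt n}$ with respect to a uniform subset of that size. Hence for each $\eps>0$ the decreasing event
\[
\mathcal D=\big\{|S|\le qn,\ \text{and every $w\neq v$ has at most $(qr+\eps)n$ neighbours in $S$}\big\}
\]
has probability at least $1-2e^{-\sqrt n}$.

In $\partial_{vw}H$, replace by $r$ the edges that meet neither $v$ nor $w$. What remains is a polynomial in the degrees of $v$ and $w$ and their codegree, whose nonconstant coefficients are nonnegative. On $\mathcal D$ it is at most $\Psi_r(q)+C\eps$. So for small $\eps$, every one-site conditional probability of $\mu_v(\cdot\mid\mathcal D)$ is at most $q'$. This gives the required domination.
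\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:low}(b)]
Start two copies from typical Erd\H os--R\'enyi graphs at two different attracting densities. By Lemma~\ref{l:macro} they stay apart for time $e^{cn}$, which gives the lower bound.

For the upper bound we build a coupling of cost $O(n)$, in which the dynamics is interrupted by boundedly many sweeps at deterministic times. The sweeps are not modified, so Lemma~\ref{l:cost} applies unchanged to the resulting product of kernels.

\emph{One round.} Suppose that the upper envelope is distributed as $G(n,\bar q)$, with $\bar q>p^*$ and $\varphi(\bar q)<\bar q$. Initially $\bar q=1$. Let $p\ge p^*$ be the largest attracting point below $\bar q$, so that $\varphi(z)\le z$ on $[p,\bar q]$. Push with $\eta=-R/n$ for time $2n$. For large $R$, \eqref{e:crude} shows that the density has drift at most $-1/n$ whenever it is above $p$. Its martingale part has variance $O(1/n)$ over this period. So, with probability as close to one as we wish, the envelope ends regular, with
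\[
p-o(1)\le\rho\le p+O(n^{-1/2}).
\]

If $p=p^*$, we stop. Otherwise push with $\eta=-R'n^{-1/2}$ for one more unit of time. Given $K'$, a large $R'$ brings the density to some $r\le p-K'n^{-1/2}$ with $r=p-o(1)$. The regularity constant does not depend on $R'$. The two pushes together cost $O(n)$.

Take $q_0$ from Lemma~\ref{l:down}. Choose $q<q'$ slightly above $q_0$, with $\sigma(\Psi_p(q))<q'<p$ and $\varphi(q')<q'$. By the last part of \eqref{e:amgm}, for all $y\ge q$,
\[
\Lambda_r(y)-\Lambda_r(q_0)\le\Lambda_p(y)-\Lambda_p(q_0)-c(p-r)\le-cK'n^{-1/2}.
\]
So \eqref{e:margin} holds when $K'$ is large. Perform a sweep, and replace the upper envelope by the graph $G(n,q')$ given by Lemma~\ref{l:sweep}. Since $p^*<q'<p$, boundedly many rounds bring the upper envelope to $p^*$.

\emph{The lower envelope.} Now start a lower envelope from the empty graph, and raise it to $p^*$ by the symmetric procedure. Between sweeps, Lemma~\ref{l:macro} keeps the upper envelope near $p^*$. Before each sweep, add independent edges to the upper envelope to raise its density to $\bar r+o(1)$, where $\bar r$ is a constant slightly above $p^*$. We have $\Phi(y)<\Phi(\bar r)$ for $y>\bar r$, and $\Phi'(\bar r)<0$. So by \eqref{e:amgm} all maximizers of $\Lambda_{\bar r}$ are less than $\bar r$. Lemma~\ref{l:sweep} then applies, with $q$ just above the largest of them and some $q'\in(p^*,\bar r)$. Thus the upper envelope is near $p^*$ after the sweep as well. When both envelopes are near $p^*$, Lemma~\ref{l:end} makes all copies coalesce. The whole procedure succeeds with probability at least $1/2$.

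\emph{Removing the sweeps.} We have found a product $\mathcal K$ of $O(n)$ kernels, each a star update or some $P_t$ with $t\le n^3$, such that any two rows of $\mathcal K$ are within total variation distance $1-e^{-Cn}$. Since $\min\mu\ge e^{-Cn^2}$, there is $m\le e^{Cn}$ with $\|\mathcal K^mg\|\le\frac12\|g\|$ for all $g$ of mean zero, where the norm is that of $L^2(\mu)$.

Let $\mathcal E$ be the Dirichlet form of the Glauber dynamics. Every factor $\mathcal K_i$ is a contraction of $L^2(\mu)$ and satisfies $\|g-\mathcal K_ig\|^2\le e^{Cn}\mathcal E(g)$. For $P_t$ this follows from the spectral theorem. For a star update it follows from the Poincar\'e inequality on the cube, since the conditional law of a star is within a factor $e^{Cn}$ of uniform. Telescoping gives
\[
\tfrac12\|g\|\le\|g-\mathcal K^mg\|\le m\sum_i\|g-\mathcal K_ig\|\le e^{Cn}\mathcal E(g)^{1/2}.
\]
So the spectral gap is at least $e^{-Cn}$. As $\log(1/\min\mu)=O(n^2)$, we conclude that $\tmix\le e^{Cn}$.
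\end{proof}

\section{The edge--triangle model}\label{s:triangle}

Let the graphs be an edge and a triangle. Then $A(z)=3\beta_2z$, $B(z)=\beta_2$ and $\Gamma_0(z)=-2\beta_2z^3$. The equation $\Phi''=0$ reads $12\beta_2z^2(1-z)=1$, so there are at most three fixed points, counted with multiplicity. A point $p\in(0,1)$ is a degenerate fixed point exactly when
\begin{equation}\label{e:curve}
\beta_2=\frac1{12p^2(1-p)},\qquad 2\beta_1=\log\frac p{1-p}-\frac1{2(1-p)} .
\end{equation}
There is then exactly one attracting point. Substitution gives
\[
b=\frac{1+5p-18p^2}{8p},\qquad\text{and}\qquad k=2,\quad a=\frac{2-3p}{2p(1-p)}\quad\text{if }p\ne\tfrac23 .
\]
At $p=2/3$ we have $k=3$, $a=-9/4$ and $b=-11/16$, in agreement with the drift correction in \cite{LSSX}. Let $p_0=(5+\sqrt{97})/36$ be the zero of $b$. Theorem~\ref{t:crit} gives the following.

\begin{corollary}
Along the critical curve \eqref{e:curve},
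\[
\tmix=\begin{cases}
(1+o(1))\,\dfrac{\pi}{2\sqrt{ab}}\;n^{5/2}& p<p_0\text{ or }p>2/3,\\[2mm]
\Theta(n^{8/3})& p=p_0,\\[1mm]
e^{\Theta(\sqrt n)}& p_0<p<2/3,\\[1mm]
(1+o(1))\,\frac1{18}\big(\frac{32}{33}\big)^{2/3}\,n^{8/3}\log n& p=2/3 .
\end{cases}
\]
There is cutoff in the first and last cases.
\end{corollary}

Both parts of Theorem~\ref{t:low} also occur on open sets of parameters. On the first order transition curve \cite{RY}, the function $\Phi$ has two global maximizers. Both are nondegenerate and robust, and they remain so under small perturbations. Hence $\tmix=e^{\Theta(n^2)}$ near that curve.

On the other hand, let $p$ be small, and take $\beta_2=1/(24p^2)$ and $2\beta_1=\log(p/(1-p))-1/4$. Then $p$ is a fixed point with $\varphi'(p)=(1-p)/2$. As $p\to0$,
\[
\Lambda_p(1)=2\beta_1+\frac1{8p}\to\infty,\qquad \Lambda_p(p)\to0 .
\]
So $p$ is not robust, and the global maximizer of $\Phi$ is the only other attracting point. These conditions are open, and they give $\tmix=e^{\Theta(n)}$. The lower bound of \cite{BBS} therefore has the right exponent on this part of the low temperature phase.

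\begin{thebibliography}{99}

\bibitem{ATW} M.~Arnaudon, A.~Thalmaier and F.-Y.~Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. {\em Bull. Sci. Math.}, 130:223--233, 2006.

\bibitem{BE} D.~Bakry and M.~\'Emery. Diffusions hypercontractives. In {\em S\'eminaire de Probabilit\'es XIX}, pages 177--206. Springer, 1985.

\bibitem{BBS} S.~Bhamidi, G.~Bresler and A.~Sly. Mixing time of exponential random graphs. {\em Ann. Appl. Probab.}, 21:2146--2170, 2011. arXiv:0812.2265.

\bibitem{BNN} G.~Bresler, D.~Nagaraj and E.~Nichani. Metastable mixing of Markov chains: efficiently sampling low temperature exponential random graphs. arXiv:2208.13153.

\bibitem{CD} S.~Chatterjee and P.~Diaconis. Estimating and understanding exponential random graph models. {\em Ann. Statist.}, 41:2428--2461, 2013.

\bibitem{CV} S.~Chatterjee and S.~R.~S.~Varadhan. The large deviation principle for the Erd\H os--R\'enyi random graph. {\em European J. Combin.}, 32:1000--1017, 2011.

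\bibitem{CCZ} Z.~Chen, Z.~Chen and X.~Zhang. Discrete isoperimetric inequalities via curvature. arXiv:2609.24687.

\bibitem{Potts} P.~Cuff, J.~Ding, O.~Louidor, E.~Lubetzky, Y.~Peres and A.~Sly. Glauber dynamics for the mean-field Potts model. {\em J. Stat. Phys.}, 149:432--477, 2012.

\bibitem{Fr} D.~Freedman. On tail probabilities for martingales. {\em Ann. Probab.}, 3:100--118, 1975.

\bibitem{FKS} J.~Friedman, J.~Kahn and E.~Szemer\'edi. On the second eigenvalue of random regular graphs. In {\em Proc. 21st STOC}, pages 587--598, 1989.

\bibitem{GN} S.~Ganguly and K.~Nam. Sub-critical exponential random graphs: concentration of measure and some applications. {\em Trans. Amer. Math. Soc.}, 377:2261--2296, 2024.

\bibitem{LLP} D.~Levin, M.~Luczak and Y.~Peres. Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability. {\em Probab. Theory Related Fields}, 146:223--265, 2010.

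\bibitem{LP} D.~Levin and Y.~Peres. {\em Markov Chains and Mixing Times}. Second edition, American Mathematical Society, 2017.

\bibitem{LSSX} S.-H.~Liu, Q.-M.~Shao, H.~Shi and J.-Y.~Xu. Critical fluctuations in the edge--triangle exponential random graph models. arXiv:2610.41781.

\bibitem{MZ} J.-S.~Miao and Y.-K.~Zhao. Quantitative non-Gaussian and Gaussian approximation for exponential random graphs in the single-phase critical regime. arXiv:2611.05318.

\bibitem{RY} C.~Radin and M.~Yin. Phase transitions in exponential random graphs. {\em Ann. Appl. Probab.}, 23:2458--2471, 2013.

\bibitem{SMZ} R.~J.~Samanta, S.~Mukherjee and J.~Zhang. Mixing phases and metastability for the Glauber dynamics on the $p$-spin Curie--Weiss model. arXiv:2412.16952.

\bibitem{Wang} S.~Wang. Optimal mixing of Glauber dynamics for the Sherrington--Kirkpatrick model at $\beta<1/2$. arXiv:2608.22159.

\bibitem{Win} V.~Winstein. Concentration via metastable mixing, with applications to the supercritical exponential random graph model. arXiv:2503.07571.

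\end{thebibliography}
\end{document}
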